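\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defini}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}

\title{The Structure Theorem for Ordinary Lines in the Full Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that if $n$ points in the real plane span at most $Kn$ ordinary lines, where $K\geq 1$ is arbitrary, then all but $O(K)$ of them lie on a cubic curve, and the set differs in $O(K)$ points from one of three standard examples. The bound is tight. Green and Tao proved this for $K\leq(\log\log n)^c$. In particular, a set with $o(n^2)$ ordinary lines has all but $o(n)$ of its points on a cubic.
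\end{abstract}

\section{Introduction}

The Szemer\'edi--Trotter theorem~\cite{ST}, together with its extensions to the complex plane~\cite{To,Za} and to arbitrary fields~\cite{Le}, limits the number of lines that contain many points of a finite set. One of its main consequences is Beck's theorem~\cite{Be}: a set of $n$ points either has a constant fraction of its points on one line, or it spans $\Omega(n^2)$ lines. Incidence bounds do not tell whether these lines contain two points or three. A line with exactly two points of the set is called \emph{ordinary}, and the following sets in the real projective plane span only $O(n)$ ordinary lines.
\begin{itemize}\itemsep -2pt
\item[(a)] A finite subset of a line.
\item[(b)] A projective image of the set that consists of the vertices of a regular $m$-gon and the $m$ points at infinity on its chords.
\item[(c)] A coset $H\oplus x$, with $3x\in H$, of a finite subgroup $H$ of the group of smooth real points of an irreducible cubic curve.
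\end{itemize}
We call these sets \emph{models}. Green and Tao~\cite[Theorem~1.5]{GT} proved that a set with at most $Kn$ ordinary lines differs from a model in $O(K)$ points, provided that $n\geq\exp\exp(CK^C)$. From this they derived the Dirac--Motzkin conjecture and the solution of the orchard problem for large $n$. Their theorem applies to sets with at most $n(\log\log n)^c$ ordinary lines. For larger $K$, they showed that the set can be covered by $O(K)$ cubics. We are not aware of any earlier result that produces a single cubic even from the bound $n^{1.01}$. We remove the restriction on $K$ altogether.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $K\geq1$ and a set $P$ of $n$ points in the real projective plane spans at most $Kn$ ordinary lines, then $P$ can be turned into a model by adding and deleting at most $CK$ points.
\end{theorem}

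The dependence on $K$ is optimal for all $K\leq n$. If we add $K$ generic points to a model of size $n$, we get a set with $O(Kn)$ ordinary lines, and every cubic misses at least $K-9$ of its points.

The proof occupies Sections~\ref{pre}--\ref{CombL}. Its local part is due to Green and Tao: few ordinary lines force triangular grids in the dual arrangement, and every grid comes from a cubic. When $K$ is a small multiple of $n$, this gives only grids of bounded size. The new part is the passage from these grids to one global curve. We do not try to optimize $C$.

\paragraph{Corollaries.}
The following statements are derived from Theorem~\ref{main} in Subsection~\ref{ss-cor}. The first is the analogue of Beck's theorem for ordinary lines.

\begin{coro}\label{beck}
There is a constant $c_1>0$ such that if every cubic curve misses at least $k$ points of an $n$-point set, then the set spans at least $c_1kn$ ordinary lines.
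\end{coro}

A set of $n$ points spans fewer than $n^2/6$ lines with exactly three points. The next result describes all sets that come close to this bound in the orchard problem.

\begin{coro}\label{orchard}
If $K\geq1$ and $n$ points span at least $n^2/6-Kn$ lines with exactly three points, then they differ in $O(K)$ points from a model of type {\rm(c)}.
\end{coro}

Jamison~\cite{Ja} proved that $n$ points in $\R^2$, no three collinear, determine exactly $n$ directions only if they form an affinely regular polygon. He conjectured that such a set is contained in an affinely regular polygon as long as it determines at most $2n-O(1)$ directions. Pilatte~\cite{Pi} settled the case of $n+1$ directions. We confirm the conjecture in a range of linear length.

\begin{coro}\label{jamison}
There is a constant $c_2>0$ such that, for all sufficiently large $n$, every set of $n$ points in $\R^2$ with no three collinear that determines exactly $m\leq(1+c_2)n$ directions is contained in the vertex set of an affinely regular $m$-gon.
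\end{coro}

\paragraph{Possible generalizations.}
Elekes and Szab\'o~\cite{ES} conjectured that $cn^2$ three-point lines, for any fixed $c>0$, force ten points onto a cubic. Our method needs $c$ close to $1/6$, and it does not settle that conjecture. We also do not know what happens in the complex plane. The Szemer\'edi--Trotter bound is available there, but we rely on Euler's formula and on the order of points along a real line.

\begin{conj}
If $K\geq 1$ and $n$ points in $\C^2$ span at most $Kn$ ordinary lines, then all but $O(K)$ of them lie on a cubic curve.
\end{conj}

\section{Preliminaries}\label{pre}

Throughout, $P$ is a set of $n$ points that are not all collinear, $t$ is the number of its ordinary lines, and $n$ is sufficiently large. Implied constants are absolute unless a subscript indicates otherwise. A \emph{cubic} may be reducible, and irreducibility is understood over $\C$.

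\subsection{Outline}

\begin{itemize}
\item[(i)] All but $O(t)$ vertices of the dual arrangement are surrounded by a triangular grid. Each such vertex determines a cubic, which is irreducible, a conic and a line, a triangle, or three concurrent lines.
\item[(ii)] Only $O(t)$ vertices have a cubic of the last type (Concurrency Lemma, Section~\ref{ConL}). A grid of this type must end, and beyond its end we find equally spaced defects along dual lines. A count of the branchings of a binary tree shows that the same defects cannot serve many different scales.
\item[(iii)] For the other types, an induction on scales with cuttings shows that a typical cubic has a component with $\Omega(n)$ points of $P$ (Growth Lemma, Section~\ref{GroL}).
\item[(iv)] The boundedly many curves obtained in this way are reduced to a single cubic, and every point off this cubic is shown to cause $\Omega(n)$ defects (Section~\ref{CombL}).
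\end{itemize}

\subsection{Regular vertices}

The material of this subsection follows~\cite[Sections~3--5]{GT}. For a point $p$, let $p^*$ be its dual line. The lines $p^*$, $p\in P$, divide the projective plane into vertices, edges and faces. A vertex corresponds to a line spanned by $P$. The points of $P$ on that line are the \emph{points of the vertex}, and their number is its \emph{multiplicity}. Let $t_k$ be the number of vertices of multiplicity $k$, so that $t_2=t$, and let $f_k$ be the number of faces with $k$ sides. Euler's formula gives Melchior's identity~\cite{Me}
\[
t=3+\sum_{k\geq4}(k-3)t_k+\sum_{k\geq4}(k-3)f_k,
\]
and hence
\begin{equation}\label{melchior}
\sum_{k\geq4}kt_k\leq4t,\qquad \sum_{k\geq4}kf_k\leq 4t.
\end{equation}

A vertex is \emph{flat} if it has multiplicity three and all six faces around it are triangles. It is \emph{$r$-regular} if every vertex within graph distance $r$ from it is flat. By~\eqref{melchior}, the total multiplicity of the non-flat vertices is $O(t)$. Every vertex that is not $r$-regular can be reached from a non-flat vertex by a path of length at most $r$ whose other vertices have degree six. Therefore
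\begin{equation}\label{few}
\mbox{the vertices that are not $r$-regular have total multiplicity $O_r(t)$.}
\end{equation}
We say \emph{regular} for $20$-regular, and call all other vertices \emph{irregular}.

Let $\Lambda=\{(i,j,k)\in\Z^3:i+j+k=0\}$ be the triangular lattice, with the distance given by the maximum norm. Its balls are \emph{hexagons}, and $H(w,s)$ denotes the hexagon of radius $s$ about $w$. A \emph{lattice line} is obtained by fixing one coordinate.

If $v$ is $r$-regular, we can unfold the arrangement around $v$ onto $H(0,r)$, uniquely up to the symmetries of the hexagon. Opposite edges at a flat vertex lie on the same line. So we obtain three \emph{families} of points $a_i,b_j,c_k\in P$, $|i|,|j|,|k|\leq r$, such that $(i,j,k)\in H(0,r)$ represents a flat vertex whose points are $a_i,b_j,c_k$. The lines $b_j^*$ and $c_{-j}^*$ cross $a_0^*$ at $2r+1$ consecutive flat vertices, and these are distinct if $n>4r+1$. By symmetry, all points of the three families are distinct. For $r=20$, we call this structure the \emph{grid} of $v$.

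\begin{lemma}\label{local}
The three families of a regular vertex $v$ consist of smooth points of a cubic $\gamma(v)$, and no other cubic contains four points of each family. If $L$ is a line component of $\gamma(v)$, then $L$ contains one family and is disjoint from the other two. The points of that family are consecutive in the cyclic order of $P\cap L$.
\end{lemma}

\proof
For $(i,j,k)\in H(0,20)$, call the line through $a_i,b_j,c_k$ a \emph{transversal}. It contains no other point of $P$. For $(i,j,k)\in H(0,19)$, the transversals of its six neighbors form two triples of lines that meet in the nine points $a_{i+e},b_{j+e},c_{k+e}$, $|e|\leq1$. By Chasles' theorem, a cubic through eight of these points passes through the ninth.

Choose a cubic $\gamma$ through $a_2$ and eight of the nine points with indices in $\{-1,0,1\}$. Chasles' theorem at the centers $(0,0,0)$, $(1,-1,0)$, $(1,0,-1)$, $(0,-1,1)$, $(0,1,-1)$, $(-1,1,0)$, in this order, shows that $\gamma$ contains all points with indices in $[-2,2]$. If it contains those with indices in $[-q,q]$, $2\leq q\leq19$, then the center $(q,-1,1-q)$ gives $a_{q+1}\in\gamma$, and the other five new points follow by symmetry. Thus $\gamma$ contains the three families.

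At most three transversals are components of $\gamma$, and every other transversal meets $\gamma$ exactly in its three points, each with multiplicity one. Every point of a family lies on more than three transversals, so it is smooth. A line component $L$ contains exactly one of the three points of each transversal that is not a component. Hence $L$ is not itself a transversal, since some of these transversals avoid any three given points of the grid. The indicator function of $L$ therefore satisfies $\chi(a_i)+\chi(b_j)+\chi(c_k)=1$ on $H(0,20)$. Comparing neighboring lattice points, we see that $\chi(a_i)$, $\chi(b_j)$, $\chi(c_k)$ are arithmetic progressions with a common difference. As their values are $0$ and $1$, they are constant, so $L$ contains one family and misses the others.

It follows that every component of degree $e$ contains $e$ families, and uniqueness follows from B\'ezout's theorem. Finally, suppose that $L$ contains the points $a_i$. The duals of the points of $P\cap L$ cross $b_0^*$ in their cyclic order, and the lines $a_i^*$ cross it at consecutive vertices.
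\qed

\medskip
By Lemma~\ref{local}, adjacent regular vertices have the same cubic. A \emph{stretch} is a maximal sequence of consecutive regular vertices along a line $p^*$. All vertices of a stretch have the same cubic, and it contains all of their points.

A regular vertex $v$ has one of four \emph{types}, according to whether $\gamma(v)$ is
\begin{center}
(I) irreducible,\quad (II) an irreducible conic and a line,\\
(III) three non-concurrent lines,\quad (IV) three concurrent lines.
\end{center}

\subsection{Nets}\label{ss-nets}

Let $v$ be of type III or IV, and let $L_A,L_B,L_C$ be the lines containing its families. The smooth points of $\gamma(v)$ on each line have a projective coordinate with values in the multiplicative group $\R^*$ (type III) or the additive group $\R$ (type IV), such that three points, one from each line, are collinear if and only if their coordinates combine to the identity. As in the proof of Lemma~\ref{local}, the families are progressions in this group with a common difference $g$. Their points are distinct, so $g$ has infinite order.

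We extend the progressions to points $a_i,b_j,c_k$ for all $i,j,k\in\Z$, which need not belong to $P$. The resulting triple of sequences, up to the symmetries of $\Lambda$, is the \emph{net} of $v$. It identifies $(i,j,k)\in\Lambda$ with the point $a_i^*\cap b_j^*\cap c_k^*$ of the dual plane.

The shift $a_i\mapsto a_{i+1}$ extends to a projective transformation $\varphi$ of $L_A$. Its fixed points are the singular points of $\gamma(v)$ on $L_A$: two in type III, and one in type IV. We call $\{\varphi,\varphi^{-1}\}$ the \emph{step} of $v$ on $L_A$. By Lemma~\ref{local},
\begin{equation}\label{step}
\mbox{the step of $v$ on $L_A$ is determined by $P\cap L_A$ and the point $a_0$,}
\end{equation}
because it shifts the five consecutive points of $P\cap L_A$ centered at $a_0$.

The \emph{core} $G\subset\Lambda$ of a net is the finite set of regular vertices that have this net. A point of $\Lambda\setminus G$ at distance at most $8$ from $G$ is a \emph{fringe} point. Put
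\[
\varepsilon_0=10^{-8},\qquad s_0=10^{12}.
\]
A point $v\in G$ is \emph{deep} if $H(v,s_0)\subset G$, and \emph{shallow} otherwise.

\begin{lemma}\label{fringe}
The total number of shallow points and fringe points in all nets is $O(t)$.
\end{lemma}
\proof
Such a point is within distance $s_0$ of some $u\in G$ that has a lattice neighbor outside $G$. This neighbor is a vertex adjacent to $u$. If it were regular, it would have the same net as $u$, so it is irregular. By~\eqref{few}, there are $O(t)$ regular vertices adjacent to irregular ones, and each has at most one net.
\qed

\medskip
Given a hexagon $H$ of radius $s$, call a lattice line \emph{rich} if it contains at least $s/2$ points of $G\cap H$.

\begin{lemma}\label{hexagon}
Every deep point $v\in G$ is the center of a hexagon $H$ of radius $s\geq s_0$ such that $N=|H\setminus G|$ satisfies $3\varepsilon_0s^2\leq N\leq4\varepsilon_0s^2$, and at least $N/2$ points of $H\setminus G$ lie on two rich lines.
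\end{lemma}
\proof
Take the least $s$ with $|H(v,s)\setminus G|\geq\varepsilon_0|H(v,s)|$. It exists since $G$ is finite, and $s>s_0$. The bounds on $N$ follow from $|H(v,s)|=3s^2+3s+1$. A lattice line that meets $H$ has more than $s$ points in $H$. So in each direction at most $2N/s$ of these lines are not rich, and at most $3(2N/s)^2\leq48\varepsilon_0N$ points lie on two lines that are not rich.
\qed

\medskip
We also use the finite Vitali covering lemma: among finitely many balls, one can select disjoint ones whose threefold dilates cover all centers. It has the following consequence.

\begin{lemma}\label{vitali}
Let $V,Y\subset\Lambda$ be finite. If every point of $V$ is the center of a hexagon in which $Y$ has density at least $c$, then $|V|=O(|Y|/c)$.
\end{lemma}

\section{Concurrency Lemma}\label{ConL}

\begin{lemma}{\bf (Concurrency Lemma)}\label{concurrent}
The number of regular vertices of type {\rm IV} is $O(t)$.
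\end{lemma}

\subsection{Exposed vertices}

For every $p\in P$, remove a point of $p^*$ that is not a vertex. Identify the rest with $\R$ by an affine coordinate in which all vertices are positive. Let $X_p$ be the set of irregular vertices on $p^*$; by~\eqref{few}, $\sum_p|X_p|=O(t)$.

A dyadic interval $[m2^e,(m+1)2^e)$, $m,e\in\Z$, is \emph{branching} if both of its halves meet $X_p$. There are at most $|X_p|$ branching intervals, since a binary tree has fewer branchings than leaves.

\begin{lemma}\label{three}
If $x<y<z$ are in $X_p$, and $h_1\leq y-x$, $h_1\leq z-y$, $z-x\leq h_2$, then $y$ lies in a branching interval of length between $h_1$ and $2h_2$.
\end{lemma}
\proof
The smallest dyadic intervals $I\supset\{x,y\}$ and $I'\supset\{y,z\}$ are branching and longer than $h_1$. Their midpoints lie in $(x,y]$ and $(y,z]$, respectively, and both are multiples of $\min(|I|,|I'|)/2$. Hence $\min(|I|,|I'|)\leq2h_2$.
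\qed

\medskip
For a regular vertex $u$ on $p^*$, let $h(u)$ be its distance to the nearest other vertex on $p^*$. Let $c_0>0$ be a small absolute constant, to be determined in Subsection~\ref{ss-conproof}.

\begin{defini}
The vertex $u$ is \emph{exposed on $p^*$} if, for some $\rho\geq1$, the interval of radius $\rho h(u)$ about $u$ contains at least $c_0\rho$ branching intervals with lengths between $c_0h(u)$ and $h(u)/c_0$. It is \emph{exposed} if this holds on one of its three lines.
\end{defini}

\begin{lemma}\label{exposed}
The number of exposed vertices is $O(t)$.
\end{lemma}
\proof
Fix $p$ and a power $h$ of two. The vertices exposed on $p^*$ with $h\leq h(u)<2h$ are at mutual distances at least $h$. Apply the Vitali covering lemma to their intervals. The dilate of a selected interval contains $O(\rho)$ of these vertices. The selected interval itself contains at least $c_0\rho$ branching intervals with lengths in $[c_0h,2h/c_0]$. So the number of these vertices is at most a constant times the number of branching intervals with lengths in that range. Each branching interval is counted for $O(1)$ values of $h$, so the sum over $h$ is $O(|X_p|)$. Now sum over $p$.
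\qed

\subsection{Points outside the core}

Fix a net of type IV with core $G$. Consider a lattice line that meets $G$, say the one with first coordinate $i$. Then $a_i\in P$. Define $b_y\in L_B$ for all real $y$ by the formula for the progression, and put $M(y)=a_i^*\cap b_y^*$. This is a projective parametrization of $a_i^*$. Using $L_C$ instead of $L_B$ only reverses and translates the parameter. We say that $(i,j,k)$ is \emph{dirty on this line} if each of the three arcs
\begin{equation}\label{arcs}
M([j-8,j-4]),\qquad M([j-2,j+2]),\qquad M([j+4,j+8])
\end{equation}
contains an irregular vertex. The definition for the other two directions is symmetric.

\begin{lemma}\label{trichotomy}
Suppose that $w=(i,j,k)\notin G$, that the lattice lines through $w$ given by $a_i$ and $b_j$ both meet $G$, and that $w$ is dirty on neither of them. Then either $w$ is a fringe point, or $G$ is disjoint both from the third lattice line through $w$ and from the diagonal $\{(i',j',k')\in\Lambda:i'-j'=i-j\}$.
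\end{lemma}
\proof
By Lemma~\ref{local}, the points $b_{j-20},\ldots,b_{j+20}$ are consecutive points of $P\cap L_B$, and similarly for $a_{i-20},\ldots,a_{i+20}$. One of the arcs~\eqref{arcs} contains only regular vertices, so these lie in one stretch. The cubic of the stretch contains five points of $L_B$, and so it has $L_B$ as a component. Let $u=a_i^*\cap b_{j'}^*$, $|j'-j|\leq8$, be a vertex of the stretch. Its family on $L_B$ consists of consecutive points of $P\cap L_B$ centered at $b_{j'}$. Hence $w=a_i^*\cap b_j^*$ is a flat vertex in the grid of $u$, at distance at most $8$ from $u$.

In the same way, $w$ is at distance at most $8$ from a regular vertex $u'$ on $b_j^*$, in the grid of $u'$, where $L_A\subset\gamma(u')$. Both grids contain the hexagon of radius $12$ about $w$. Thus $\gamma(u)=\gamma(u')$, and this cubic contains $L_A\cup L_B$. By~\eqref{step}, the steps of $u$ on $L_A$ and $L_B$ are those of our net. They have only one fixed point, so $u$ has type IV. Its net contains the two sequences $(a_{i'})$ and $(b_{j'})$, possibly with one of them reversed relative to the other.

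If there is no reversal, then $u$ has the given net. So $u\in G$, and $w$ is a fringe point.

Otherwise, the third point $c'\in P$ of the vertex $w$ is collinear with $a_{i'}$ and $b_{j'}$ whenever $i'-j'=i-j$. It lies on neither $L_A$ nor $L_B$. It does not lie on $L_C$ either, since the lines $a_ib_j$ and $a_{i+1}b_{j+1}$ meet $L_C$ in the distinct points $c_k$ and $c_{k-2}$. A point of $G$ on the diagonal would therefore have $c'$ as a fourth point, which is impossible. Also, $c_k\notin P$ because $w$ has multiplicity three, so the third lattice line through $w$ misses $G$.
\qed

\subsection{Proof of the Concurrency Lemma}\label{ss-conproof}

Fix a net of type IV, and let $Y\subset\Lambda$ consist of its fringe points and the exposed points of its core $G$. Let $v\in G$ be deep, and take $H$, $s$, $N$ from Lemma~\ref{hexagon}. We show that
\begin{equation}\label{dense}
|Y\cap H|=\Omega(s^2).
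\end{equation}
By Lemma~\ref{vitali}, the number of deep points is then $O(|Y|)$. Summing over all nets and using Lemmas~\ref{fringe} and~\ref{exposed} completes the proof.

First we bound the number of points of $H$ that satisfy the second alternative of Lemma~\ref{trichotomy}, for one pair of directions. At most $N/s$ lattice lines of the third direction meet $H$ and miss $G$. Put $\theta=10^{-5}$. At most $N/(\theta s)$ diagonals miss $G$ and have at least $\theta s$ points in $H$. The diagonals with fewer points lie near two corners of $H$, and they contain at most $2\theta^2s^2$ points of $H$ altogether. The number in question is thus at most
\[
\frac Ns\cdot\frac N{\theta s}+2\theta^2s^2\leq\frac N{250}+\frac N{150}<\frac N{18}.
\]
There are three pairs of directions. So, by Lemmas~\ref{hexagon} and~\ref{trichotomy}, at least $N/3$ points of $H$ are fringe points or are dirty on a rich line.

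If $N/6$ of them are fringe points, then \eqref{dense} holds. Assume therefore that at least $N/6\geq\varepsilon_0s^2/2$ points are dirty on a rich line. At most $7s$ lattice lines meet $H$, each in at most $3s$ points. Hence at least $\varepsilon_0s/12$ rich lines have at least $\beta s$ dirty points in $H$ each, where $\beta=\varepsilon_0/28$. It remains to find $\Omega(s)$ exposed points of $G\cap H$ on each of these lines.

Consider one of them, given by $a_i$, say. In the coordinate chosen on $a_i^*$, its parametrization $M$ is a real M\"obius function. Discard the indices $j$ within distance $\beta s/4$ of the pole of $M$, if it has a finite pole. At least $\beta s/3$ dirty points and at least $s/3$ points of $G\cap H$ remain. Let $J$ be the set of real numbers within distance $8$ of a remaining index. Then $J$ has diameter at most $3s$, and it stays at distance at least $\beta s/8$ from the pole. So $|M'|$ varies by a bounded factor on $J$. The identity $|M(y)-M(z)|=|y-z|\,|M'(y)M'(z)|^{1/2}$ shows that, for some $h>0$,
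\begin{equation}\label{bilip}
|M(y)-M(z)|=\Theta(h|y-z|)\qquad\mbox{for all }y,z\in J.
\end{equation}

For a remaining dirty index $j$, the arcs~\eqref{arcs} contain three irregular vertices at mutual distances $\Theta(h)$. Lemma~\ref{three} gives a branching interval of length $\Theta(h)$ within distance $O(h)$ of $M(j)$. By~\eqref{bilip}, each interval arises from $O(1)$ indices, so we obtain $\Omega(s)$ distinct branching intervals.

Now let $u=M(j)$ be a remaining point of $G\cap H$. Its two edges on $a_i^*$ are $M([j-1,j])$ and $M([j,j+1])$, so $h(u)=\Theta(h)$. All the branching intervals just found are within distance $O(sh)$ of $u$. The implied constants are absolute, so $u$ is exposed if $c_0$ is a sufficiently small absolute constant. This proves~\eqref{dense}.
\qed

\section{Growth Lemma}\label{GroL}

We attach one or three \emph{units} to every regular vertex of type I, II or III, and a set $P_U\subseteq P$ to every unit $U$.
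\begin{itemize}\itemsep -2pt
\item In type I the unit is the cubic, and in type II it is the conic. In both cases $P_U=P\cap U$.
\item In type III the units are the three pairs $U=(L,\{\varphi,\varphi^{-1}\})$ formed by a line component and the step on it. Here $P_U$ is the set of points $a$ such that $\varphi^{-2}a,\varphi^{-1}a,a,\varphi a,\varphi^2a$ are five consecutive points of $P\cap L$, in this order.
\end{itemize}
The \emph{label} of a vertex is the set of its units. Adjacent regular vertices have the same label. Distinct units on the same line have disjoint sets $P_U$. Together with B\'ezout's theorem, this gives $|P_U\cap P_{U'}|\leq9$ for any two distinct units.

\begin{lemma}{\bf (Growth Lemma)}\label{growth}
Let $0<\eta<1$ and $n\geq n_0(\eta)$. The number of regular vertices of types {\rm I--III} that have a unit $U$ with $|P_U|<\eta n$ is at most $O(\sqrt\eta\,n^2)+O_\eta(t)$.
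\end{lemma}

\subsection{Counting at one scale}

Let $S$ be sufficiently large, and let $Q\subseteq P$ have at most $S$ points. Write $\ell_U=|P_U\cap Q|$, and call $U$ \emph{heavy} if $\ell_U\geq S^{0.8}$.

\begin{lemma}\label{cell}
The sum of $\ell_U$ over all heavy units is at most $2S$. For every $\lambda>0$, there are $O(\lambda^{1/2}S^{3/2})$ regular vertices of types {\rm I--III} whose points lie in $Q$, whose units are all heavy, and which have a unit with $\ell_U\leq\lambda$.
\end{lemma}
\proof
For any $m\leq S^{0.8}/9$ heavy units, inclusion--exclusion gives
\[
S\geq\sum\ell_U-\frac{9m^2}2\geq\frac12\sum\ell_U .
\]
In particular $m\leq2S^{0.2}$. So there are fewer than $S^{0.8}/9$ heavy units in all, and the first claim follows.

A vertex of type I or II is determined by two of its points that lie on its unit. Hence these types contribute at most $\sum\ell_U^2\leq2S\min(\lambda,S)$ vertices, the sum being over the heavy units with $\ell_U\leq\lambda$.

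Consider a label of type III whose units have sizes $\ell_1\leq\ell_2\leq\ell_3$, where $\ell_1\leq\lambda$. It accounts for at most $\ell_1\ell_2\leq\lambda^{1/2}(\ell_1\ell_2\ell_3)^{1/2}$ vertices. Its three steps have the same pair of multipliers $\{g,g^{-1}\}$, and a unit is determined by this pair and its two fixed points. For a given pair of multipliers, define a symmetric matrix $W$, indexed by points of the plane: put $W_{xy}=\ell_U^{1/2}$ if $U$ is a heavy unit with these multipliers and fixed points $x,y$, and put $W_{xy}=0$ if there is no such unit. The fixed points of the three units of a label are the corners of a triangle. Therefore
\[
\sum_{\rm labels}(\ell_1\ell_2\ell_3)^{1/2}\leq\operatorname{tr}W^3\leq(\operatorname{tr}W^2)^{3/2}=\Bigl(2\sum_U\ell_U\Bigr)^{3/2},
\]
where labels and units are restricted to the given multipliers. Summing over all pairs of multipliers gives at most $(4S)^{3/2}$.
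\qed

\subsection{Proof of the Growth Lemma}

We use the cutting lemma~\cite{CF}; see also~\cite[Lemma~4.5.3]{Ma}. For any $n$ lines in $\R^2$ and $1\leq S\leq n$, the plane can be subdivided into $O(n^2/S^2)$ possibly unbounded triangles, the interior of each of which is crossed by at most $S$ of the lines. We apply it to the dual lines, in an affine chart that contains all vertices. Cuttings were introduced into incidence geometry in~\cite{CEGSW}.

Call a regular vertex $v$ of type I, II or III \emph{$S$-stable} if, on each of its three lines, at least $S^{0.9}$ of the vertices within $S$ edges of $v$ are regular and have the same label as $v$. For every unit $U$ of such a vertex, these vertices supply at least $S^{0.9}$ distinct points of $P_U$. Indeed, in types I and II, each of the vertices on a line $p^*$ through $v$ has a point other than $p$ on $U$. In type III the same is true if we choose $p$ outside the line of $U$.

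\begin{lemma}\label{scale}
Let $S$ be sufficiently large and $T=S^{1.1}\leq n$. All but $O(n^2T^{-1/200})$ of the $S$-stable vertices are $T$-stable.
\end{lemma}
\proof
Take a cutting into $O(n^2/T^2)$ triangles, each crossed by at most $T$ lines. Fix a triangle $\Delta$, and let $Q$ be the set of points whose duals cross its interior. These lines cut \emph{chords} from $\Delta$, and each chord has at most $T$ vertices in the interior of $\Delta$. We discard vertices of $\Delta$ in three steps.

First discard the corners of $\Delta$, the endpoints of the chords, and the first and last $\lceil S\rceil$ interior vertices of each chord. These are $O(ST)=O(T^{1.91})$ vertices, and they include all vertices on the boundary of $\Delta$. If $v$ is $S$-stable and remains, then the vertices that witness its stability are interior to $\Delta$. So each unit of $v$ has at least $S^{0.9}\geq T^{0.8}$ points in $Q$, and it is heavy at scale $T$.

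Next discard the remaining $S$-stable vertices that have a unit with at most $T^{0.99}$ points in $Q$. By Lemma~\ref{cell}, there are $O(T^{1.995})$ of them. The $S$-stable vertices that are left use at most $2T^{0.01}$ units, and hence $O(T^{0.03})$ labels.

Finally, for every chord and each of these labels, discard the interior vertices of the chord with that label if there are fewer than $T^{0.9}$ of them. This removes $O(T\cdot T^{0.03}\cdot T^{0.9})$ vertices.

Every $S$-stable vertex that survives is $T$-stable. Summing the losses over all triangles proves the lemma.
\qed

\proof[Proof of Lemma~\ref{growth}]
Let $R$ be large in terms of $\eta$. Put $S_0=n$ and $S_{j+1}=S_j^{1/1.1}$, and let $S_J$ be the last term that is at least $R$, so that $S_J<R^{1.1}$. Every $(\lceil R^{1.1}\rceil+20)$-regular vertex of type I, II or III is $S_J$-stable. By~\eqref{few}, this excludes $O_\eta(t)$ vertices. By Lemma~\ref{scale}, all but
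\[
O\Bigl(n^2\sum_{j<J}S_j^{-1/200}\Bigr)=O(n^2R^{-1/200})
\]
of the $S_J$-stable vertices are $n$-stable. We choose $R$ so that this is $O(\sqrt\eta\,n^2)$. The units of an $n$-stable vertex are heavy for $Q=P$ and $S=n$. Lemma~\ref{cell} with $\lambda=\eta n$ completes the proof.
\qed

\section{Combination of the two Main Lemmas}\label{CombL}

\begin{lemma}{\bf (Combination Lemma)}\label{combine}
There is an absolute constant $\delta>0$ such that if $n\geq1/\delta$ and $t\leq\delta n^2$, then all but $n/100$ points of $P$ lie on an irreducible cubic, or on the union of an irreducible conic and a line.
\end{lemma}
\proof
Let $\eta$ be a small constant. We choose $\delta$ small in terms of $\eta$, so that all terms $O_\eta(t+n)$ below are at most $\sqrt\eta\,n^2$. A quantity of order $O(\sqrt\eta\,n^2)$ is called \emph{negligible}.

An irreducible curve of degree at most three is \emph{large} if it contains at least $\eta n$ points of $P$, and a unit $U$ is \emph{large} if $|P_U|\geq\eta n$. By inclusion--exclusion, as in Lemma~\ref{cell}, there are at most $2/\eta$ large curves and at most $2/\eta$ large units. The set $Z$ of points of $P$ that lie on two large curves has size $O_\eta(1)$. A regular vertex of type I, II or III is \emph{solid} if all its units are large. A pair $\{p,q\}\subset P$ is \emph{standard} if the line $pq$ is large or the vertex $p^*\cap q^*$ is solid.

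\smallskip
\noindent{\bf Step 1: The number of non-standard pairs is negligible.}
Let $k$ be the number of points of $P$ on the line $pq$. There are $t$ pairs with $k=2$. The non-standard pairs with $k=3$ are negligible by~\eqref{few} and Lemmas~\ref{concurrent} and~\ref{growth}. By~\eqref{melchior}, there are $O_\eta(t)$ pairs with $4\leq k\leq\eta^{-1/2}$. By the Szemer\'edi--Trotter theorem, $O(n^2/k^3+n/k)$ lines contain at least $k$ points. Summing over dyadic ranges, we get $O(\sqrt\eta\,n^2+\eta n^2)$ pairs with $\eta^{-1/2}<k<\eta n$.

\smallskip
\noindent{\bf Step 2: The number of solid vertices of type III is negligible.}
Consider the nets of type III whose three units are large. A \emph{gap} of such a net is a point of $\Lambda\setminus G$ that lies on two lattice lines meeting $G$. By Lemmas~\ref{hexagon} and~\ref{vitali}, the number of deep points of $G$ is at most a constant times the number of gaps. In view of Lemma~\ref{fringe}, it suffices to show that the total number of gaps is negligible.

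To a gap we assign the two points of $P$ given by these lattice lines, say $a_i\in L_A$ and $b_j\in L_B$. These points and their two units determine the net: the third line joins the fixed points other than $L_A\cap L_B$, and the step on $L_A$ determines $g^{\pm1}$. Consequently, there are $O_\eta(n)$ gaps for which $a_i$ or $b_j$ lies in $Z$.

Suppose that $a_i,b_j\notin Z$. Then $L_A$ and $L_B$ are the only large curves through $a_i$ and $b_j$, respectively. By~\eqref{step}, the pair $\{a_i,b_j\}$ determines the two units, so it is assigned to only one gap. We claim that it is not standard. The line $a_ib_j$ is not large, since it differs from $L_A$. If the vertex $a_i^*\cap b_j^*$ were solid of type I or II, then $a_i$ or $b_j$ would lie on a large curve of degree at least two. If it were solid of type III, then $L_A$ and $L_B$ would be two of its lines, with the same steps by~\eqref{step}. It would then have the given net and belong to $G$. This proves the claim, and Step~1 applies.

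\smallskip
\noindent{\bf Step 3: Solid vertices of type II.}
Such a vertex has two points on a large conic and one point on the line component $L$ of its cubic. Call the vertex \emph{exceptional} if $L$ is not large but this third point lies on a large curve. Count the exceptional vertices along the lines $p^*$ with $p$ on the conic. In one stretch, $L$ is fixed and the third points are distinct. A line that is not large meets the large curves in at most $6/\eta$ points. There are $O(t+n)$ stretches in all, so the number of exceptional vertices is $O_\eta(t+n)$.

\smallskip
\noindent{\bf Step 4: Conclusion.}
Partition $P\setminus Z$ into \emph{parts}: one part for each large curve, and a singleton for each point on no large curve. Let $P_3$ be the union of the parts on large cubics, $P_2$ the union of those on large conics, and $P_1$ the union of all other parts. By Steps~1--3, apart from a negligible number of exceptions, two points of $P\setminus Z$ either lie in the same part, or one lies in $P_1$ and the other in $P_2$.

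If the largest part of $P_e$ misses $x$ of its points, then at least $x^2/2$ pairs in $P_e$ belong to different parts. So each $P_e$ has all but $O(\eta^{1/4}n)$ of its points in one part. Moreover, $|P_3|\cdot|P_1\cup P_2|$ is negligible, so one of the two factors is $O(\eta^{1/4}n)$. The lemma follows if $\eta$ is small enough.
\qed

\subsection{Proof of Theorem~\ref{main}}

We need the following stability result from additive combinatorics.

\begin{propo}[{\cite[Proposition~A.5]{GT}}]\label{additive}
There is an absolute constant $\varepsilon>0$ with the following property. Let $A,B,D$ be subsets of an abelian group whose sizes are within $K$ of $m$, where $K\leq\varepsilon m$. If $a+b\notin D$ for at most $Km$ pairs $(a,b)\in A\times B$, then there are a finite subgroup $H$ and elements $x,y$ such that $A$, $B$, $D$ differ from $x+H$, $y+H$, $x+y+H$, respectively, in $O(K)$ elements.
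\end{propo}

Let $\delta>0$ be a sufficiently small absolute constant. If $P$ is collinear, there is nothing to prove. If $K>\delta n$, we may delete all points of $P$. So assume that $1\leq K\leq\delta n$. Then Lemma~\ref{combine} gives a cubic $\gamma$ that misses $k\leq n/100$ points of $P$; call these points \emph{outliers}. For an outlier $p$, the line $p^*$ has at most $|X_p|+1$ stretches, and the cubic of each of them contains $p$. We show that $|X_p|=\Omega(n)$. Since $\sum_p|X_p|=O(t)=O(Kn)$, this gives $k=O(K)$.

\smallskip
\noindent{\bf Case 1: $\gamma$ is irreducible.}
The dual of every point of $P\cap\gamma$ crosses $p^*$. An irregular vertex on $p^*$ has at most three points on $\gamma$. A stretch has at most nine, because its cubic differs from $\gamma$. Thus $0.99n\leq12|X_p|+9$, and $k=O(K)$.

Let $A$ be the set of points of $P$ that are smooth points of $\gamma$. We use the group law in which three points sum to zero if and only if they are collinear. If $x,y\in A$ are distinct and $\ominus(x\oplus y)\notin A$, then the line $xy$ is ordinary or contains an outlier. So at most $2t+kn+n=O(Kn)$ ordered pairs satisfy $x\oplus y\notin\ominus A$. Apply Proposition~\ref{additive} to $A$, $A$, $\ominus A$. The first two cosets overlap, so they are equal. Hence $A$ is within $O(K)$ points of a coset $H\oplus x$, and $\ominus A$ is within $O(K)$ points of $H\oplus2x$. It follows that $3x\in H$, and $P$ differs in $O(K)$ points from a model of type~(c).

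\smallskip
\noindent{\bf Case 2: $\gamma$ is the union of an irreducible conic $\sigma$ and a line $L$.}
Put $\ell=|P\cap L|$ and $m=|P\cap\sigma\setminus L|$, so that $\ell+m+k=n$. The $m$ points on the conic span $\binom m2$ lines, and every other point of $P$ lies on at most $m/2$ of them. Each of the $m$ points is also joined to $P\cap L$ by $\ell$ lines, of which at most $m+k$ contain a third point. Therefore
\begin{equation}\label{two}
t\geq\frac{m(2m-n-1)}2\qquad\mbox{and}\qquad t\geq m(\ell-m-k).
\end{equation}
The first inequality gives $m\leq0.6n$, and hence $\ell\geq0.39n$.

Let $p$ be an outlier. Every vertex on $p^*$ has at most one point on $L$. If a stretch on $p^*$ has more than three points on $L$, then its cubic consists of $L$ and a possibly reducible conic through $p$, which meets $\sigma$ in at most four points. Each vertex of such a stretch has one point on $L$ and one point other than $p$ on this conic, outside $L$. With at most four exceptions, the latter point is an outlier. Each outlier occurs at only one vertex of $p^*$, so
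\[
\ell\leq|X_p|+4(|X_p|+1)+k.
\]
Thus $|X_p|=\Omega(n)$ and $k=O(K)$.

If $m\leq n/4$, the second inequality in~\eqref{two} gives $m\leq4K$. Then $P$ differs in $O(K)$ points from a model of type~(a).

If $m>n/4$, then \eqref{two} shows that both $m$ and $\ell$ are $n/2+O(K)$. The sets $\sigma\setminus L$ and $L\setminus\sigma$ can each be parametrized by a group $\Gamma$, so that two points of the conic and a point of the line are collinear if and only if their parameters sum to zero. The group is $\R^*$, $\R$ or $\R/\Z$, according to whether $L$ meets $\sigma$ in two, one or no real points. Let $A$ and $D$ be the parameters of the points of $P$ on the conic and on the line, respectively. As in Case~1, only $O(Kn)$ pairs $(x,y)\in A\times A$ satisfy $x+y\notin-D$. By Proposition~\ref{additive}, $A$ and $D$ are within $O(K)$ elements of cosets $x+H$ and $-2x+H$ of a finite subgroup $H$. Since $|H|>2$, we have $\Gamma=\R/\Z$. After a projective transformation, $\sigma$ is a circle, $L$ is the line at infinity, and the two cosets are a regular polygon and the directions of its chords. This is a model of type~(b).
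\qed

\subsection{Proofs of the corollaries}\label{ss-cor}

\proof[Proof of Corollary~\ref{beck}]
Every model lies on a cubic, so Theorem~\ref{main} gives $k\leq C\max(1,t/n)$. If $k>C$, then $t\geq kn/C$. If $1\leq k\leq C$, then the set is not collinear, and $t\geq3n/7$ by the theorem of Kelly and Moser~\cite{KM}.
\qed

\proof[Proof of Corollary~\ref{orchard}]
We may assume that $K$ is at most a small multiple of $n$. At most $3Kn$ pairs of points lie outside the three-point lines. In particular $t\leq3Kn$, and no line contains $n/3$ points. So the model given by Theorem~\ref{main} cannot be of type (a) or~(b).
\qed

\proof[Proof of Corollary~\ref{jamison}]
Let $P$ be the given set, and let $D$ be the set of its $m\geq n-1$ directions, viewed as points at infinity. Put $K=\max(1,m-n)$. Every ordinary line of $P\cup D$ contains one point of $P$ and one of $D$, so there are $nm-n(n-1)=O(Kn)$ such lines. Apply Theorem~\ref{main} to $P\cup D$. If $c_2$ is small, the model cannot be of type (a) or~(c). It is therefore of type~(b), and its line is the line at infinity. Thus $P$ differs in $O(K)$ points from an affinely regular polygon $\Pi$, inscribed in an ellipse.

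Each of the $|\Pi|$ chord directions of $\Pi$ is realized by at least $|\Pi|/2-1$ disjoint chords, so it belongs to $D$. Suppose that there is a point $p\in P\setminus\Pi$. If $q\in P\cap\Pi$ and the line $pq$ has a chord direction, then this line either is tangent to the ellipse or contains a second vertex of $\Pi$. That vertex is not in $P$, since $P$ has no three collinear points. So there are only $O(K)$ such points $q$. The other lines $pq$ give $n-O(K)$ further directions, whence $m\geq2n-O(K)$, a contradiction. Hence $P\subseteq\Pi$ and $|\Pi|=m$.
\qed

\end{document}
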